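\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}

\newcommand{\Holant}{{\rm Holant}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\modP}{\#_p{\rm P}}
\newcommand{\T}{{\tt T}}

\begin{document}

\title{{\bf Dichotomy for Holant* Problems Modulo an Odd Prime Power on Any Domain Size}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Holant$^*$ problem asks for the value of a tensor network made from a fixed set of constraint functions and arbitrary unary functions. We classify these problems in modular counting. Let $p$ be an odd prime, and let $\cF$ be any finite set of functions, not necessarily symmetric, on any finite domain, with values in the algebraic closure of $\mathbb{F}_p$. Then $\Holant^*(\cF)$ is either computable in polynomial time, or $\modP$-hard even on planar graphs. The same classification holds modulo every power of $p$. One algorithm, which chooses a separate holographic transformation for each edge of the input, covers all tractable cases. For hardness we construct a binary function of rank 2 and work on the Boolean domain that it exposes. Interpolation and positivity are not available in this setting, and we use finite semigroups in their place.
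\end{abstract}

\section{Introduction}

Graph homomorphisms, counting constraint satisfaction problems (\#CSP) and Holant problems are three increasingly expressive ways to write a counting problem as a sum of products. In a Holant problem the edges of a graph are variables over a finite domain $D$, and each vertex applies a constraint function to its edges. Matchings and edge colorings are the standard examples. If all equality functions are available we obtain \#CSP. If instead all unary functions are available we obtain the class called Holant$^*$~\cite{CLX09}.

Over the complex numbers, dichotomy theorems are known on every finite domain for graph homomorphisms~\cite{CCL} and for \#CSP~\cite{Bulatov,DR,CC}. For Holant problems on the Boolean domain, the classification began with Holant$^*$~\cite{CLX09,CLX11} and was recently completed by Liu, Meng and Wang~\cite{LMW}. Larger domains have been much more resistant. Cai, Lu and Xia~\cite{CLX13} classified Holant$^*$ for one symmetric ternary function on domain size 3, and Cai and Ihm~\cite{CI25,CI26} extended this to sets of functions. On domain size 4, a single symmetric ternary function has been treated by Liu, Fan and Cai~\cite{LFC} when it is 0-1 valued, and by Li~\cite{Li} when it is real. Cai, Guo and Williams~\cite{CGW14} handled ternary functions that are invariant under all permutations of the domain.

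Counting modulo a prime $p$ has a theory of its own. Valiant~\cite{Val06} found a Holant problem that is easy modulo 7 and hard modulo 2, so an answer over $\mathbb{C}$ does not determine the answer modulo $p$. On the Boolean domain, modular \#CSP was classified by Faben~\cite{Faben} and by Guo, Huang, Lu and Xia~\cite{GHLX}, and symmetric parity Holant problems by Guo, Lu and Valiant~\cite{GLV}. On larger domains, Bulatov and Kazeminia settled unweighted graph homomorphisms~\cite{BK22} and obtained partial classifications for 3-element and conservative \#CSP~\cite{BK25}. They point to weights in a finite field as the main remaining difficulty. Apart from results on \#CSP, we know of no published modular Holant dichotomy on a domain of size greater than 2.

Our main theorem classifies Holant$^*$ in every odd characteristic. Let $K$ be the algebraic closure of $\mathbb{F}_p$, with $p$ odd. For every finite domain and every finite set $\cF$ of $K$-valued functions, $\Holant^*(\cF)$ is either in polynomial time or $\modP$-hard, and hardness holds on planar graphs. There is no assumption on arity or symmetry. We also show that passing from $p$ to a power of $p$ does not change the classification.

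The starting point is the method of~\cite{CLX13}. There, one varies a unary function until a determinant vanishes, and so obtains a binary function of rank 2. This function marks a Boolean domain inside $D$, which becomes visible after a holographic transformation and is isolated by interpolation. Isotropic vectors block the construction, and they also account for an additional tractable family.

Three things have to be added to this method. First, we treat isotropic vectors on the input instance, where they form invariant subspaces that the algorithm can remove. Second, every invertible matrix over a finite field has finite order, so chains of gadgets cannot be used to interpolate. We use this finiteness in the opposite way. The linear spans of chain gadgets form a finite semigroup, and its structure shows that a fully simplified instance either has value zero or has a chain spanning all matrices. Third, on larger domains an edge can carry two independent wires, as it does for the function ${\rm tr}(XYZ)$ on $2\times2$ matrices. Then restricting to rank 2 can destroy all ternary interaction. We prove that either the simplified instance falls apart into closed loops, or the restriction can be made so that a ternary interaction survives.

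Several other ideas are borrowed. The weight count in Lemma~\ref{lem:invariant} is of the kind used for vanishing signatures~\cite{CGW16}. Invariant subspaces and spanning chains are familiar from matrix product states~\cite{PVWC}. Lemma~\ref{lem:blocks} uses the Clifford theory of graded algebras~\cite{Dade}, and moving an operator between the arguments of a tensor is the idea behind adjoint algebras and centroids~\cite{Wilson}. Preserving indecomposability under unary functions, and using the two types of indecomposable Boolean ternary functions~\cite{DVC}, follow Backens~\cite{Backens} and Backens and Goldberg~\cite{BG}.

We do not settle $p=2$, and our criterion is not an explicit list of forms like the one in~\cite{CLX13}. The remarks in Section~\ref{sec:statement} describe these limits.

\section{Preliminary}

\subsection{Definitions}

Throughout, $p$ is an odd prime, $K$ is the algebraic closure of $\mathbb{F}_p$, and $D$ is a set of size $q$. A \emph{signature} is a function $D^k\to K$. A \emph{signature grid} $\Omega$ over a set $\cF$ is a multigraph in which each vertex $v$ carries some $F_v\in\cF$, with the incident edges as ordered inputs. The problem $\Holant(\cF)$ is to compute
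\[
\Holant_\Omega=\sum_{\sigma:E\to D}\ \prod_v F_v(\sigma|_{E(v)}).
\]
A grid is \emph{planar} if it can be drawn in the plane with the inputs of each vertex in counterclockwise order.

Let $\cU$ be the set of all unary signatures. We say that $\Holant^*(\cF)$ is in polynomial time if $\Holant(\cF\cup\cU_0)$ is so for every finite $\cU_0\subset\cU$. It is $\modP$-hard if $\Holant(\cF\cup\cU_0)$ is so for some finite $\cU_0$. Here $\modP$ consists of the \#P functions taken modulo $p$, and reductions are polynomial time Turing reductions. Each of these problems takes values in a fixed finite field.

\subsection{Networks and Holographic Reduction}

We need to give every edge its own vector space. A \emph{network} $N$ is a connected multigraph in which each edge consists of two \emph{legs} $a$ and $\bar a$, carrying mutually dual finite-dimensional spaces $V_a$ and $V_{\bar a}$. Each vertex $v$ carries a \emph{tensor} $t_v$, which is a multilinear form on the spaces of its legs. The value $Z(N)$ is the Holant sum taken in dual bases. It does not depend on these bases; this is Valiant's holographic reduction~\cite{Val08}, with a separate matrix on each edge. A connected grid is a network with $V_a=K^D$.

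An \emph{$N$-gadget} is built from copies of the vertices of $N$. A copy of a leg $a$ is either joined to a copy of $\bar a$, or left dangling, or given a vector of $V_a$ as its argument. We call such a vector a \emph{plug}; it plays the role of a unary signature. A gadget defines a tensor on its dangling legs. An \emph{$N$-grid} is an $N$-gadget without dangling legs. An \emph{$N$-tree} is an $N$-gadget that has no plugs and whose graph is a tree.

\begin{definition}
A network $N$ is \emph{hard} if, for some finite set of plugs, it is $\modP$-hard to evaluate connected $N$-grids that contain at least one plug.
\end{definition}

A tensor $t$ is \emph{concise} at a leg $a$ if plugging a nonzero vector into $a$ never gives the zero tensor. Equivalently, the map that $t$ defines from the tensor product of its other spaces to $V_{\bar a}$ is onto.

\subsection{Notations for Walks}

Suppose all vertices of $N$ have degree at least 3. If $a\ne b$ are legs of one vertex, plugging all its other legs gives a linear map $V_a\to V_{\bar b}$, called a \emph{slice}. A \emph{walk} $\omega$ is a sequence of legs $a_0,\dots,a_k$, with $k\ge1$, such that $a_i$ and $\bar a_{i+1}$ are distinct legs of one vertex. It defines an $N$-tree which is a path, and whose other dangling legs are its \emph{side legs}. For plugs $u$ on the side legs we get a product of slices
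\[
A_\omega(u):V_{a_0}\to V_{a_k}.
\]
Let $L_\omega$ be the span of all $A_\omega(u)$. The walk is \emph{full} if $L_\omega=\Hom(V_{a_0},V_{a_k})$. The reverse walk $\bar\omega=(\bar a_k,\dots,\bar a_0)$ has the transposed operators.

If all tensors are concise, then $L_\omega V_{a_0}=V_{a_k}$ and the members of $L_\omega$ have no common kernel. In that case every walk containing a full walk is full.

\begin{fact}\label{fact:walks}
There is a walk from any leg to any leg.
\end{fact}

\begin{proof}
Give each step through a vertex of degree $d$ the weight $1/(d-1)$. The resulting matrix on legs is doubly stochastic, so each weak component of its digraph is strongly connected. Any two legs of a vertex have a common successor, and $N$ is connected. Hence there is only one weak component.
\end{proof}

\subsection{Decomposition}

Let $S$ be a nonzero subspace of $\bigotimes_{i\in I}Y_i$. Its \emph{support} on $E\subseteq I$ is the smallest subspace $S_E$ with $S\subseteq S_E\otimes\bigotimes_{i\notin E}Y_i$. We say that $S$ is a product along a partition of $I$ if it is the tensor product of its supports on the blocks.

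\begin{fact}\label{fact:unique}
If $S$ is a product along two partitions, then it is a product along their common refinement.
\end{fact}

\begin{proof}
If $S=\bigotimes_F S_F$, then $S_E=\bigotimes_F S_{E\cap F}$. Substitute this into $S=\bigotimes_E S_E$.
\end{proof}

So there is a finest such partition. In particular a nonzero tensor has a finest factorization over its legs. We call the factors its \emph{components}, and the tensor is \emph{indecomposable} if there is only one.

\begin{fact}\label{fact:tree}
Consider a tree of nonzero tensors, each concise at its non-dangling legs. Its tensor $T$ is nonzero. Suppose $T=\bigotimes_jT_j$ along a partition of the dangling legs. Then every edge space has a factorization $\bigotimes_jV^{(j)}$, dual on the two legs, and every vertex tensor factors accordingly as $\bigotimes_j t^{(j)}$. The $t^{(j)}$ form a tree whose tensor is proportional to $T_j$.
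\end{fact}

\begin{proof}
Cutting an edge leaves two branches. By induction from the leaves, each branch maps the tensor product of its dangling spaces onto the space of the opposite leg. Hence $T\ne0$, and the two spaces of the edge are identified with the supports of $T$ on the two branches. These supports are the products of the supports of the $T_j$. This factors the edge spaces, their pairing, and the surjections. A vertex tensor is recovered from $T$ by applying right inverses of the surjections around it, and these inverses can be chosen as products.
\end{proof}

We say that $T_j$ \emph{passes through} an edge if $\dim V^{(j)}\ge2$ there. A component passes through an edge exactly when it has dangling legs on both sides.

An operator $z\in\End(V_a)$ \emph{moves} to another leg $b$ of $t$ if $t(zx_a,x_b,\dots)=t(x_a,z'x_b,\dots)$ identically, for some $z'\in\End(V_b)$.

\begin{fact}\label{fact:move}
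Let $t$ be concise at $a$. If $z,w\in\End(V_a)$ move to two different legs, then $zw=wz$.
\end{fact}

\begin{proof}
Both $t(zwx_a,x_b,x_c,\dots)$ and $t(wzx_a,x_b,x_c,\dots)$ equal $t(x_a,z'x_b,w'x_c,\dots)$.
\end{proof}

\subsection{Known Theorems}

\begin{theorem}[\cite{Faben,GLS}]\label{thm:bis}
For every prime $p$, counting the independent sets of a bipartite graph modulo $p$ is $\modP$-complete.
\end{theorem}

Besides the theorems of Burnside and Wedderburn on finite-dimensional algebras, we use two textbook results.

\begin{theorem}\label{thm:algebra}
\begin{enumerate}
\item Every finite semigroup $\mathcal S$ has an idempotent $E$ such that $E\mathcal SE$ is a group with identity $E$~\cite{CP}.
\item If the image of an irreducible variety under a morphism to ${\rm GL}_2(K)$ contains the identity, then it generates a closed connected subgroup. A closed connected subgroup with no invariant line contains ${\rm SL}_2(K)$~\cite{Borel}.
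\end{enumerate}
\end{theorem}

\subsection{Polynomial Argument}

A property holds for \emph{generic} plugs if it holds outside the zero set of a nonzero polynomial in their entries. As $K$ is infinite, finitely many generic properties can be met at once. This is the polynomial argument of~\cite{CLX13}.

We also use the elementary fact that in a linear space of matrices of rank at most 1, all members have a common column factor or all have a common row factor.

\begin{fact}\label{fact:generic}
Suppose two or more given legs of a nonzero tensor lie in one component. Then generic plugs on all other legs leave an indecomposable tensor.
\end{fact}

\begin{proof}
The other components become nonzero scalars. So it suffices to plug one leg of an indecomposable tensor $T$ of arity at least 3. The results form a linear space. The tensors that factor along a given bipartition form a closed set. If the generic result were decomposable, the whole linear space would lie in one of these finitely many sets. Its members would have a common factor, and this would be a factor of $T$.
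\end{proof}

Thus two legs lie in the same component if and only if generic plugs elsewhere leave a matrix of rank at least 2.

\section{Statement of the Dichotomy Theorem}\label{sec:statement}

The criterion refers to the simplification rules and the obstructions defined in Section~\ref{sec:rules}.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime and let $\cF$ be a finite set of $K$-valued signatures on a finite domain. If the rules lead from some connected grid over $\cF\cup\cU$ to an obstruction, then $\Holant^*(\cF)$ is $\modP$-hard, even on planar grids. Otherwise $\Holant^*(\cF)$ is in polynomial time.
\end{theorem}

For counting modulo $p^k$, the role of $K$ is taken by the union $\Lambda_k$ of the Galois rings of characteristic $p^k$. It contains $\mathbb{Z}/p^k$, and $\Lambda_k/p\Lambda_k=K$. The unary signatures then take values in $\Lambda_k$.

\begin{theorem}\label{thm:powers}
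Let $\cF$ be a finite set of $\Lambda_k$-valued signatures. If $\Holant^*(\cF\bmod p)$ is $\modP$-hard, then so is $\Holant^*(\cF)$. Otherwise $\Holant^*(\cF)$ is in polynomial time.
\end{the\iffalse\fi orem}

\noindent{\bf Remarks:}
1. The algorithm is the same for all $\cF$. On any input it either returns the value or finds an obstruction. We do not claim that the criterion is decidable from $\cF$.\\
2. The free unary signatures range over all of $K$, just as they range over $\mathbb{C}$ in~\cite{CLX13}. We do not classify the variant in which they are confined to $\mathbb{F}_p$.\\
3. That $p$ is odd is used only in Section~\ref{sec:boolean}, but the algorithm does miss tractable problems when $p=2$. For example, the number of matchings of a graph with adjacency matrix $A$ is congruent to $\det(I+A)$ modulo 2.

\subsection{Canonical Forms for Networks}\label{sec:rules}

A family of subspaces $P_a\subseteq V_a$ is \emph{invariant} if every slice $V_a\to V_{\bar b}$ maps $P_a$ into $P_{\bar b}$. It is \emph{proper} unless all $P_a$ are zero or all $P_a$ equal $V_a$. We apply the following rules, each only when no earlier rule applies.

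\begin{description}
\item[R0.] If a space or a tensor is zero, the value is zero. If the network is a single vertex of degree at most 2, evaluate it.
\item[R1.] If a vertex has degree at most 2, contract an edge joining it to another vertex.
\item[R2.] If a vertex tensor is decomposable, replace the vertex by its components.
\item[R3.] If there is a proper invariant family, replace the network by the two networks of Lemma~\ref{lem:invariant}, and add their values.
\item[R4.] If some $N$-tree is decomposable, replace the edges by the strands and the vertices by the pieces of Lemma~\ref{lem:strands}.
\end{description}

When a rule disconnects the network, we treat the connected parts separately and multiply their values. A network is \emph{reduced} if no rule applies.

If R0--R3 do not apply, then all tensors are concise. Indeed, if $t_v$ is not concise at $b$, take $P_{\bar b}$ to be the image of $t_v$ in $V_{\bar b}$, and take the whole space at every other leg. This is a proper invariant family.

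Let $\omega$ be a walk from $a$ to $b$ in a reduced network. A \emph{splitting} of $\omega$ consists of factorizations $V_a=\bigotimes_jX_j$ and $V_b=\bigotimes_jX'_j$, with factors of dimension 1 allowed, and a distribution of the side legs among the indices $j$, such that
\[
A_\omega(u)=\bigotimes_jA_j(u_j),\qquad A_j(u_j):X_j\to X'_j .
\]
Part $j$ \emph{crosses} if $A_j$ has generic rank at least 2. The \emph{width} of $\omega$ is the largest number of crossing parts in a splitting. It is at least 1, by Fact~\ref{fact:generic}. By Fact~\ref{fact:tree} a splitting restricts to every subwalk, and crossing parts remain crossing. So extending a walk cannot increase its width.

\begin{definition}
An \emph{obstruction} is a reduced network that has a full walk and a walk of width 1. A \emph{ribbon network} is a reduced network in which every edge space is a tensor product of two factors of dimension at least 2, dually on the two legs, and every vertex tensor is a product of bilinear forms on these factors.
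\end{definition}

A reduced network that is not an obstruction has value zero or is a ribbon network. This is proved in Lemmas~\ref{lem:blocks} and~\ref{lem:ribbon}.

\section{Tractability}

Let $D=\{0,1,2\}$ and $F(x,y,z)=x+y+z$. Modulo 3, the vector $(1,1,1)$ is isotropic and annihilates $F$. On any cubic graph it spans an invariant family, and R3 reduces every edge to dimension 1. Modulo any other prime the same vector is not isotropic.

For a second example, let $D=\{1,2\}^2$ and let $F((i,j),(k,l),(m,n))$ be 1 if $j=k$, $l=m$ and $n=i$, and 0 otherwise. Each edge carries two Boolean wires, and the value of a grid over $F$ is $2^c$, where $c$ is the number of closed loops formed by the wires. Ribbon networks generalize this example.

In this section we justify R3 and R4, evaluate the reduced networks that are not obstructions, and bound the running time.

\subsection{Invariant Subspaces}

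Let $P$ be an invariant family, and let $P^\perp_a\subseteq V_a$ be the annihilator of $P_{\bar a}$. Invariance says that
\begin{equation}\label{eq:invariant}
t_v(x)=0\quad\text{whenever $x_a\in P_a$ and $x_b\in P_b^\perp$ for two distinct legs $a,b$ of $v$.}
\end{equation}
The intersection $V_a^-=P_a\cap P_a^\perp$ is the isotropic part of $P$. For one leg of each edge choose a decomposition
\[
V_a=V_a^-\oplus V'_a\oplus V''_a\oplus V_a^+,\qquad P_a=V_a^-\oplus V'_a,\qquad P_a^\perp=V_a^-\oplus V''_a .
\]
The dual decomposition of $V_{\bar a}$ has the same form, with $V^\pm_{\bar a}$ dual to $V_a^\mp$. Let $N'$ and $N''$ be the restrictions of $N$ to the spaces $V'_a$ and $V''_a$.

\begin{lemma}\label{lem:invariant}
If all degrees are at least 3, then $Z(N)=Z(N')+Z(N'')$. A connected $N'$-grid with at least one plug has the same value as the corresponding $N$-grid, and likewise for $N''$.
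\end{lemma}

\begin{proof}
Expand the value according to the four summands on each edge. Give weights $-1,0,0,+1$ to $V^-,V',V'',V^+$. The two legs of an edge have opposite weights, so the total weight of each term is 0.

Consider a nonzero term. By (\ref{eq:invariant}), if one leg of a vertex has weight $-1$, then all its other legs have weight $+1$. As the degree is at least 3, the vertex then has positive weight. So no vertex has negative weight, and it follows that every leg has weight 0. By (\ref{eq:invariant}) again, no vertex has legs in both $V'$ and $V''$. By connectivity, all legs are in $V'$ or all are in $V''$.

The same count applies to a connected grid whose plugs lie in the spaces $V'_a$. There a plug excludes the second alternative.
\end{proof}

\subsection{Separating the Strands}

\begin{lemma}\label{lem:strands}
Suppose R0--R3 do not apply to $N$. Each edge space has a factorization into spaces of dimension at least 2, called \emph{strands}, with the following properties. Call the components of $t_v$, with the strands regarded as its legs, the \emph{pieces} of $v$.
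\begin{enumerate}
\item No piece contains two strands of the same leg.
\item A \emph{chain} along a walk is a choice of a strand on each of its edges, with consecutive strands in a common piece. There is a bound, depending on $N$, on the length of a walk that has two different chains.
\item If some $N$-tree is decomposable, then some edge has at least two strands.
\item For bounded degrees and dimensions, the strands can be found with polynomially many operations in the field of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $N$-trees with a marked internal copy of an edge $e$. By Fact~\ref{fact:tree}, the components of such a tree give a factorization of the space of $e$. Enlarging the tree attaches each new branch to a single component, so it can only refine this factorization. Any two marked trees lie in a common one. Hence the factorization is the same for all sufficiently large trees, and its nontrivial factors are the strands of $e$.

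In a sufficiently large tree, each piece lies in one component, and different strands of an edge lie in different components. This proves 1.

For 2, two different chains differ on the first edge, by 1. Take a finite tree $\mathcal T$ around that edge in which all its strands lie in different components. A long walk leaves $\mathcal T$ through a dangling leg, and this leg belongs to just one component of $\mathcal T$. The factorization of $\mathcal T$ extends to any larger tree, and each chain stays in one factor. So only one of the chains can reach that leg.

For 3, note that every edge has dimension at least 2, since the vertex tensors are indecomposable. If each edge has one strand, then in any tree exactly one component passes through each edge. Each vertex lies in one component, so the tree is indecomposable.

For 4, consider the complete branch of depth $R$ that feeds a leg $a$. It maps onto $V_a$, so its support on its leaves is a copy of $V_a^*$. Fact~\ref{fact:unique} gives a finest partition of the leaves, and with it a factorization $\phi^R_a$ of $V_a$. Let $\phi_a^0$ be trivial. Attaching the branch to a tensor that is concise at $a$ does not change this support. So no factorization of the result, or of a support containing these leaves, can divide a block of the partition. We may therefore replace the branch by the factors of $\phi_a^R$, regarded as legs.

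Thus $\phi^{R+1}$ is obtained from $\phi^R$ by a computation of bounded size at each vertex. The factorizations only become finer, so after $O(|E|)$ rounds they reach a fixed point $\phi$. The strands of the edge $\{a,\bar a\}$ are given by the components of the pairing on $V_a\times V_{\bar a}$, with the factors of $\phi_a$ and $\phi_{\bar a}$ regarded as legs.
\end{proof}

Rule R4 preserves the value, since it only rewrites each tensor as a product.

\subsection{Networks Without a Full Walk}

This is where we use that the tensors of a network lie over a finite field $\mathbb F$.

\begin{lemma}\label{lem:blocks}
Let $N$ be reduced, with no full walk. Then each $V_a$ is a direct sum of at least two nonzero \emph{blocks}, dually on the two legs of each edge. For any two legs $a,b$ of a vertex there is a bijection $\theta$ such that the slices map each block $W$ of $V_a$ into the block $\theta(W)$ of $V_{\bar b}$, and span it. Moreover $Z(N)=0$.
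\end{lemma}

\begin{proof}
Every $L_\omega$ has a basis over $\mathbb F$. So the spaces $L_\omega$ of the closed walks at a leg $a$ form a finite semigroup $\mathcal S_a$ under multiplication of subspaces. Their sum is an algebra with no proper nonzero invariant subspace, because such a subspace would generate a proper invariant family. By Burnside's theorem the sum is $\End(V_a)$.

Choose an idempotent $E_a$ as in Theorem~\ref{thm:algebra}, so that $\mathcal G_a=E_a\mathcal S_aE_a$ is a group. We may arrange that $E_{\bar a}=E_a^\T$. Being idempotent, $E_a$ is an algebra. Since $E_aV_a=V_a$ and $E_a$ has no common kernel, the members of $\mathcal G_a$ still sum to $\End(V_a)$.

We first show that $E_a$ is semisimple. Let $J$ be its radical and let $M\in\mathcal G_a$. Then $MJM^{-1}$ is a nilpotent ideal of $E_a$, so it lies in $J$. Hence $MJE_a\subseteq JM$, and
\[
MJV_a=MJE_aV_a\subseteq JMV_a=JV_a .
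\]
Thus $JV_a$ is invariant under $\End(V_a)$. It is not all of $V_a$, because $J$ is nilpotent. So $J=0$. The semisimple algebra $E_a$ has an identity element, and this is the identity map because $E_aV_a=V_a$.

Let $C_a$ be the commutant of $E_a$. Let $L$ be the span of the slices from $V_a$ to $V_{\bar b}$, and put $M=E_{\bar b}LE_a\supseteq L$. Take a walk $\omega$ from $\bar b$ to $a$, and put $M_1=E_aL_\omega E_{\bar b}$. Then $M_1M$ and $MM_1$ lie in the finite groups $\mathcal G_a$ and $\mathcal G_{\bar b}$. If $k$ is a multiple of both orders, then $M'=(M_1M)^{k-1}M_1$ satisfies $M'M=E_a$ and $MM'=E_{\bar b}$.

Write $1=\sum_im_im'_i$ with $m_i\in M$ and $m_i'\in M'$. For $z\in C_a$ define $\theta(z)=\sum_im_izm'_i$. Since $z$ commutes with $M'M$,
\begin{equation}\label{eq:theta}
\theta(z)m=mz\quad\text{and}\quad m'\theta(z)=zm'\qquad(m\in M,\ m'\in M').
\end{equation}
It follows that $\theta$ is an algebra homomorphism from $C_a$ to $C_{\bar b}$. Exchanging $M$ and $M'$ gives its inverse.

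By (\ref{eq:theta}), every $z\in C_a$ moves to every other leg of its vertex. There are at least two other legs, so $C_a$ is commutative by Fact~\ref{fact:move}. It is also semisimple, and we take the images of its primitive idempotents as the blocks. If there were only one block, then $E_a=\End(V_a)$, and we would have a full walk. The claims about slices follow from (\ref{eq:theta}) and conciseness.

Finally suppose $Z(N)\ne0$. Then we can choose a block on each edge so that every vertex tensor is nonzero on the chosen blocks. At each vertex the chosen blocks correspond under $\theta$. So they form a proper invariant family, a contradiction.
\end{proof}

\subsection{Networks Without a Walk of Width 1}

\begin{lemma}\label{lem:finest}
A full walk has a finest splitting: every splitting is obtained by grouping its parts.
\end{lemma}

\begin{proof}
Let $\omega$ be a full walk from $a$ to $b$, and let $Y=\Hom(V_a,V_b)$. The map $A_\omega$ extends to a surjection from the tensor product of the side spaces onto $Y$. Its transpose embeds $Y^*$ as a subspace, and every splitting makes this subspace a product along a partition of the side legs. Let $\Pi$ be the common refinement of these partitions. By Fact~\ref{fact:unique}, $Y=\bigotimes_{E\in\Pi}Y_E$ and $A_\omega=\bigotimes_EA_E$.

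Let $\cO\subseteq\End(Y)=\bigotimes_E\End(Y_E)$ be the algebra of left multiplications by $\End(V_b)$. Every splitting makes $\cO$ a product along its partition. By Fact~\ref{fact:unique}, $\cO=\bigotimes_E\cO_E$. Since $1\in\cO$, each $\cO_E=\cO\cap\End(Y_E)$ is a subalgebra. A tensor factor of a matrix algebra is a matrix algebra, so we obtain $V_b=\bigotimes_EX'_E$. Right multiplications give $V_a=\bigotimes_EX_E$ in the same way. The two actions together generate $\End(Y)$, so $Y_E=\Hom(X_E,X'_E)$.

Hence $\Pi$ belongs to a splitting. The factors of any splitting are recovered from its partition by the same intersections, so it is a grouping of this one.
\end{proof}

\begin{lemma}\label{lem:ribbon}
A reduced network with a full walk and no walk of width 1 is a ribbon network.
\end{lemma}

\begin{proof}
Let $n\ge2$ be the least width of a walk. Call a walk \emph{long} if it is full and has width $n$. Long walks exist by Fact~\ref{fact:walks}, and a walk containing a long walk is long. The finest splitting of a long walk has exactly $n$ crossing parts. Suppose one long walk contains another. Generic rank is multiplicative over tensor products, so each crossing part of the larger walk contains a crossing part of the smaller one. By counting, this is a bijection between their crossing parts.

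A long walk ending at a leg $i$ factors $V_i$. We call the $n$ factors that come from crossing parts the \emph{main} factors. Take long walks ending at two legs $i\ne j$ of a vertex $v$, and join the first to the reverse of the second through $v$. In each crossing part of the joined walk, the non-crossing parts of the two halves have generic rank 1, and so only supply plugs to $t_v$. This gives the following.

\begin{itemize}
\item[$(*)$] Regard the factors of $V_i$ and $V_j$ as separate legs of $t_v$. Then the main factors of $i$ lie in $n$ different components, and each of these contains exactly one main factor of $j$.
\end{itemize}

\noindent{\bf Step 1: All factors are main.}
Let $\gamma$ be a long walk ending at $i$. Extend it through $v$, leaving by the leg $j$, and let $m$ be a side leg of this step. By $(*)$ for the pair $i,m$, at least two components contain both a main factor of $i$ and a factor of $m$. One of them avoids $j$, so it is unaffected when $V_j$ is factored as well. Hence, in the finest splitting of the extended walk, $m$ lies in the same part as a main factor of $i$. That part crosses, and it continues to do so under further extension.

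Now for each leg $a$ fix a walk $\gamma_a$ ending at $a$, consisting of a long walk followed by a full walk $\omega$. All side legs of $\omega$ lie in crossing parts of $\gamma_a$. So a non-crossing part acts along $\omega$ by a constant matrix. Since $\omega$ is full, this matrix has size $1\times1$. Thus $\gamma_a$ factors $V_a$ into $n$ main factors and nothing else.

\medskip
\noindent{\bf Step 2: Vertices.}
Regard all these factors as legs of $t_v$. Form a bipartite graph $G$ whose nodes are the legs of $v$ and the resulting components, with an edge for each factor. Let $G_{ij}$ be obtained by replacing each of the nodes $i$ and $j$ by $n$ nodes of degree 1. The connected components of $G_{ij}$ correspond to the tensor components in $(*)$. So no connected component of $G_{ij}$ contains two factors of $i$.

Let $i,j,m$ be three legs. In $G_{im}$, at least $n-1$ factors of $i$ are joined to $m$ by paths avoiding $j$. In $G_{ij}$ all these factors are connected to $m$. Hence $n=2$.

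A component of $t_v$ contains at most one factor of each leg, and by conciseness it meets at least two legs. Suppose it meets three legs $i,j,m$. In $G_{im}$ it is connected to $j$, so the other factor of $i$ is joined to $m$ by a path avoiding $j$. Then in $G_{ij}$ both factors of $i$ are connected to $m$, which is impossible. So every component is a bilinear form.

\medskip
\noindent{\bf Step 3: Edges.}
The walk $\gamma_a$ followed by the reverse of $\gamma_{\bar a}$ is long. Each of its two crossing parts contains one factor of $V_a$ and one factor of $V_{\bar a}$. So the two factorizations are dual.
\end{proof}

In a ribbon network the bilinear forms link up into closed loops, and the value is a product of traces. The factorizations are easy to find. The two factors of a leg $a$ are paired with two different legs $b$ and $c$, because $t_v$ is indecomposable. The operators on the first factor move to $b$, and those on the second move to $c$. By Fact~\ref{fact:move} no other operators move to $b$ or $c$. So the two matrix algebras are obtained by solving linear equations over $\mathbb F$. A central simple algebra over a finite field is split, so the factorizations are defined over $\mathbb F$ as well.

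\subsection{The Algorithm}

Fix $\cF$ and a finite set $\cU_0$. On each connected part of the input grid, apply the rules as long as possible. Test each reduced network, as just described, for being a ribbon network. If it is one, multiply the traces, and otherwise return 0. By Lemmas~\ref{lem:blocks} and~\ref{lem:ribbon}, the result is correct unless an obstruction occurs.

No rule increases the maximum degree or dimension. Associate with a network that has edges the positive integer
\[
3\sum_e(\dim e)^2-(\text{number of vertices}).
\]
Each rule decreases the sum of these integers over the networks still to be evaluated, if we discard at once those that have a zero space or no edge. For R3, this holds because $\dim V'_a+\dim V''_a\le\dim V_a$ and the family is proper. For R4 it holds because $(xy)^2>x^2+y^2$ when $x,y\ge2$. So there are linearly many steps.

It remains to carry out R3. A minimal nonzero invariant family over the current field $\mathbb F$ is generated by one vector at one leg, and we try them all. Suppose there is no proper family over $\mathbb F$. Then the families of operators $z_a\in\End(V_a)$ over $\mathbb F$ that commute with all slices form a finite field $\mathbb F'$, by Schur's lemma and Wedderburn's theorem. We find it by linear algebra. If $\mathbb F'=\mathbb F$, there is no proper family over $K$ either. Otherwise $d=[\mathbb F':\mathbb F]$ lies between 2 and $q$. Over $\mathbb F'$, an eigenspace of a generator is an invariant family with $\dim P_a=\dim V_a/d$ for all $a$. Then every edge loses dimension in both $N'$ and $N''$.

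So at most $q$ field extensions occur along any branch of the recursion. All fields have bounded size, and the algorithm runs in polynomial time. This proves the tractability part of Theorem~\ref{thm:main}.

The algorithm can also recognize an obstruction, if that is wanted. The blocks of Lemma~\ref{lem:blocks} are defined over the extension of $\mathbb F$ of degree $q!$, and the blocks at one leg determine all the others. So we can try every decomposition at one leg and propagate it. A network with blocks has no full walk, and in a ribbon network every walk through enough vertices is either of width at least 2 or the value has already been computed. A reduced network that fails both tests is an obstruction.

\subsection{Prime Powers}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
The first claim follows by reducing modulo $p$. For the second we use Lemma~\ref{lem:back} and Theorem~\ref{thm:hard} below. Consider networks over a fixed Galois ring of characteristic $p^k$, with free modules as spaces, with bounded degrees and dimensions, and whose reduction modulo $p$ is not hard. We show by induction on $k$ that they can be evaluated in polynomial time. The case $k=0$ is trivial.

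Run the algorithm on the reduction. It meets no hard network, and hence no obstruction. Whenever a reduced network is not a ribbon network, find its blocks as above. Now every step is an identity that follows from the shape of the tensors in suitable dual bases: certain entries are zero, or certain tensors are products. Lift the bases and the factors to the ring. This gives tensors $t'_v\equiv t_v\pmod p$ that have the required shape exactly, so the identity holds for the network $N'$ that they define. We continue the algorithm from $N'$.

To correct for this replacement, write $t_v=t'_v+ps_v$. By multilinearity,
\[
Z(N)=Z(N')+\sum_{0<|S|<k}p^{|S|}Z(N'_S),
\]
where $N'_S$ has $s_v$ in place of $t'_v$ at the vertices $v\in S$. Expand each such $s_v$ as a sum of products of unary tensors. Then $Z(N'_S)$ becomes a sum of boundedly many terms. Apart from isolated edges, the connected parts of each term reduce modulo $p$ to grids over the reduction of $N$, so they are not hard. Their values are needed only modulo $p^{k-1}$. There are polynomially many of them, and the induction hypothesis applies.
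\end{proof}

\section{$\modP$-hardness}

The proof has two parts. We first show that hardness passes backwards through the rules, so that it is enough to consider an obstruction.

In an obstruction we then take a binary gadget whose rank is as small as possible, subject to staying at least 2 when walks are attached to it. Its image is our candidate for a Boolean domain. The difficulty is that a ternary tensor might decompose when its legs are restricted to this image. The walk of width 1 prevents this. A determinant argument then shows that the rank is exactly 2, and the full walk provides every invertible binary signature on the resulting domain.

\subsection{Reversing the Rules}

\begin{lemma}\label{lem:back}
If a rule applied to $N$ produces a hard network, then $N$ is hard.
\end{lemma}

\begin{proof}
A vertex produced by R1 is an $N$-tree with two vertices. A component produced by R2 is obtained by plugging the remaining legs with vectors on which the other components have product 1. For R3, use Lemma~\ref{lem:invariant}.

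For R4, take a connected grid $\Gamma$ made of pieces. Replace each piece by a copy of the vertex it came from, and each strand by its edge. This is well defined by part 1 of Lemma~\ref{lem:strands}. On each leg that is not joined, use a product plug: the plug of $\Gamma$ on the strand that $\Gamma$ uses there, if any, and basis vectors on the other strands.

The resulting $N$-grid has value $Z(\Gamma)$ times the value of the grid formed by the unused pieces. A non-backtracking walk among the unused pieces follows a walk in $\Gamma$, which then has two different chains. By part 2 of Lemma~\ref{lem:strands}, the unused pieces therefore form trees of bounded size. Their tensors are nonzero by Fact~\ref{fact:tree}. So we can choose the basis vectors to give each tree a nonzero value, and divide by these values. Only finitely many different plugs are used.
\end{proof}

If a grid over $\cF\cup\cU$ is hard as a network, then $\Holant^*(\cF)$ is $\modP$-hard. So, apart from planarity, it remains to prove the following.

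\begin{theorem}\label{thm:hard}
Every obstruction is hard.
\end{theorem}

\subsection{Realize a Rank 2 Binary Function}

Let $N$ be an obstruction, and let $r$ be the least generic rank of $A_\sigma$ over all walks $\sigma$. Since all $N$-trees are indecomposable, $r\ge2$. Fix a closed walk $\omega$ at a leg $a$ that contains a full walk, a walk of width 1, and a walk of generic rank $r$. Then $\omega$ and $\bar\omega$ are full and have width 1 and generic rank $r$.

If $\sigma$ is any walk starting at $a$, then $A_\sigma A_\omega$ and $A_\omega$ both have generic rank $r$. Therefore
\begin{equation}\label{eq:injective}
\text{for generic plugs, $A_\sigma$ is injective on the image of $A_\omega$.}
\end{equation}
The same holds for $\bar\omega$.

A \emph{probe} is a linear map $y:Y\to V_a$ with $\dim Y\ge2$ such that $A_\omega y$ is injective for generic plugs. Probes into $V_{\bar a}$ are defined in the same way using $\bar\omega$. An \emph{arm} for a probe is a walk that begins with two rounds of $\omega$, or of $\bar\omega$, respectively.

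\begin{lemma}\label{lem:link}
Take two or three probes $y_i:Y_i\to V_a$ or $V_{\bar a}$, with arms that end at distinct legs of one vertex. In the tree so formed, feed each probe into its arm, and put generic plugs on all other dangling legs. Then the resulting tensor on the spaces $Y_i$ is indecomposable.
\end{lemma}

\begin{proof}
First leave all the other legs dangling. Regard $y_i$ together with the first round of its arm as a single tensor $F_i$, joined to the rest by an edge $e_i$. Since the first round is full, $F_i$ is concise at $e_i$. The rest is an $N$-tree $\mathcal T$. Apply Fact~\ref{fact:tree} to the components of the whole tensor, and let $X_i$ be the component containing the leg $Y_i$.

By (\ref{eq:injective}), the generic operator from $Y_i$ to $e_i$, or to any later edge of arm $i$, has rank at least 2. So $X_i$ passes through all these edges.

Suppose a component passes through both ends of the second round of arm $i$. Its part on that round has generic rank at least 2. Otherwise, by Fact~\ref{fact:generic}, that part would factor with its two ends separated, and so would the component. Since the round has width 1, the component must be $X_i$.

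Now suppose that $X_1$ differs from every other $X_j$. A component passing through both $e_1$ and $e_j$ would pass through all edges between them, and so would equal both $X_1$ and $X_j$. Hence no component passing through $e_1$ passes through another $e_j$. Group these components together, and group all the others together. This factors the tensor of $\mathcal T$, with $e_1$ wholly in the first factor and the other $e_j$ wholly in the second. That is impossible in a reduced network.

So each $X_i$ equals some other $X_j$. As there are at most three, they are all equal. Fact~\ref{fact:generic} completes the proof.
\end{proof}

A \emph{tree gadget} is an $N$-gadget whose graph is a tree; it may have plugs. For an operator $B:V_a\to V_a$ realized by a tree gadget, let $g(B)$ be the generic rank of $A_\omega(u)BA_\omega(u')$. A generic $A_\omega$ has $g=r\ge2$. Let $r_0$ be the least value of $g$ that is at least 2, and let $B$ attain it. By (\ref{eq:injective}) and its transpose, we may replace $B$ by a generic $A_\omega(u)BA_\omega(u')$, and so assume that ${\rm rank}\,B=g(B)=r_0$. Write
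\[
B=\iota\pi,\qquad \pi:V_a\to Q,\qquad \iota:Q\to V_a,\qquad \dim Q=r_0 .
\]
Then $\iota:Q\to V_a$ and $\pi^\T:Q^*\to V_{\bar a}$ are probes.

Take a tree gadget whose dangling legs are copies of $a$ or $\bar a$, and compose these legs with $\iota$ or $\pi^\T$. We call the result a \emph{$Q$-signature}. Joining a $Q$-leg to a $Q^*$-leg is simulated by inserting $B$ between the two gadgets. A unary function on $Q$ or $Q^*$ is simulated by a plug. So grids of $Q$-signatures are $N$-grids.

\begin{lemma}\label{lem:rank2}
$\dim Q=2$.
\end{lemma}

\begin{proof}
We claim that a $Q$-signature $\beta$ on $Q\times Q$ has rank $0$, $1$ or $r_0$. Attaching $B$ to both legs of its gadget realizes $\pi^\T\beta\pi:V_a\to V_{\bar a}$. Follow this by a generic operator of a walk from $\bar a$ to $a$ that begins with $\bar\omega$. Since $\pi^\T$ is a probe, (\ref{eq:injective}) shows that the resulting operator on $V_a$ has $g={\rm rank}\,\beta$. The claim follows from the choice of $r_0$.

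Lemma~\ref{lem:link} gives an indecomposable $Q$-signature $\tau$ on $Q\times Q\times Q$. Plugging any one leg gives a matrix of rank $0$, $1$ or $r_0$. By Fact~\ref{fact:generic} a generic plug gives rank $r_0$.

Suppose $r_0\ge3$. The vectors $z$ with $\det\tau(\cdot,\cdot,z)=0$ form a hypersurface in $Q$, and they are exactly the vectors for which the rank is at most 1. The sum of two such matrices has rank at most $2<r_0$, so the hypersurface is closed under addition. It is therefore a hyperplane $\{z:\lambda(z)=0\}$, and the matrices on it have a common factor. Exchanging the first two legs if necessary, we can write
\[
\tau(x,y,z)=\lambda(z)\,\mu(x,y)+\nu(x)\,\rho(y,z),
\]
with $\nu$ linear and $\mu,\rho$ bilinear. But then every plug $y$ leaves a matrix of rank at most 2, a contradiction.
\end{proof}

\subsection{Realize All Invertible Binary Functions}

\begin{lemma}\label{lem:binary}
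Every nondegenerate bilinear form on $Q\times Q$, $Q\times Q^*$ or $Q^*\times Q^*$ is a $Q$-signature.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:link} with two probes gives one nondegenerate form of each kind. So it is enough to realize all of ${\rm GL}(Q)$. The invertible operators on $Q$ that are $Q$-signatures are closed under composition. Each has finite order, so they form a group $H$.

Join an arm for $\iota$ and an arm for $\pi^\T$ into a closed walk $\sigma$ at $a$. By Lemma~\ref{lem:link}, the operator $h(u)=\pi A_\sigma(u)\iota$ is invertible for $u$ in a nonempty open set $U$. Since $\sigma$ is full, these operators span $\End(Q)$. Fix $u_0\in U$. The operators $h(u_0)^{-1}h(u)$, for $u\in U$, generate a closed connected subgroup of $H$ that has no invariant line. By Theorem~\ref{thm:algebra} it contains ${\rm SL}(Q)$. Scaling one plug in $u_0$ gives all nonzero scalars. So $H={\rm GL}(Q)$.
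\end{proof}

\subsection{Reduction From Domain Size 2}\label{sec:boolean}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Fix a basis of $Q$. By Lemma~\ref{lem:binary} we can simulate any Boolean signature grid made of the ternary signature $\tau$, invertible binary signatures and unary signatures.

Plugging the third leg of $\tau$ gives a two-dimensional space of $2\times2$ matrices with an invertible member. By the Jordan normal form, a change of basis on each leg turns this space into the span of the matrix units $E_{11},E_{22}$, or into the span of $I,E_{12}$. Thus we can realize either the ternary {\sc Equality} or the ternary {\sc Exact-One} signature.

In the second case, join three copies of {\sc Exact-One} in a triangle. The resulting signature is 1 on inputs of odd weight and 0 otherwise. Since $p$ is odd, it equals
\[
\frac12\left(\begin{bmatrix}1\\1\end{bmatrix}^{\otimes3}-\begin{bmatrix}1\\-1\end{bmatrix}^{\otimes3}\right),
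\]
and binary signatures turn it into {\sc Equality}.

Given a connected bipartite graph with at least one edge, replace each vertex by a tree of ternary equalities, using the unary $(1,1)$ on spare inputs. Put the invertible matrix $\left[\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right]$ on each edge. The value is the number of independent sets modulo $p$. The corresponding $N$-grid is connected, contains plugs, and takes them from a fixed finite set. Independent set counts multiply over connected components, so $N$ is hard by Theorem~\ref{thm:bis}.
\end{proof}

Finally we check planarity. The even parity signature is also a transform of {\sc Equality}, so we can compute exclusive-or. The standard crossover made of three exclusive-or gates~\cite{McColl} then makes the Boolean grid planar, without changing its value. Each vertex or edge of this grid is replaced by a tree gadget, and each reduction in Lemma~\ref{lem:back} replaces vertices by trees of a fixed shape. A tree can be drawn in the plane with any prescribed order at its vertices. The only trees with three dangling legs are those for the symmetric signatures {\sc Equality} and {\sc Exact-One}, and these can be attached in whichever cyclic order their drawing requires. So the final grid over $\cF\cup\cU_0$ is planar. This completes the proof of Theorem~\ref{thm:main}.

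\end{document}
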